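\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Non-existence for the Prandtl equation]{Non-existence of solutions to the Prandtl equation beyond Gevrey class two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nonlinear Prandtl equation may have no local solution for smooth initial data. Near every shear layer with a non-degenerate critical point we construct data which belong to all Gevrey classes of index $\sigma>2$ and admit no solution with Lipschitz velocity and vorticity on any time interval. The range of $\sigma$ is optimal by the existence theorem of Dietert and G\'erard-Varet. We also show that, for any smooth outer flow, a generic smooth non-monotonic datum admits no such solution. The proofs use the vorticity as an independent variable, together with an indefinite energy.
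\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The flow of a slightly viscous fluid next to a wall is classically modelled by the Prandtl equation
\begin{equation}\label{prandtl}
\left\{
\begin{aligned}
&\pa_tu+u\pa_xu+v\pa_yu-\pa_y^2u+\pa_xP=0,\qquad \pa_xu+\pa_yv=0,\\
&u|_{t=0}=u_0,\qquad u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to+\infty}u=U .
\end{aligned}\right.
\end{equation}
Here $(x,y)\in\TT\times\RR_+$. The outer flow $U(t,x)$ and the pressure $P(t,x)$ are given smooth functions with $U_t+UU_x+P_x=0$. We address two questions:
\begin{itemize}
\item can a smooth datum fail to generate a solution, even for a short time?
\item what regularity in $x$ separates existence from non-existence?
\end{itemize}

Local solutions of finite regularity exist for data that are monotonic in $y$, by the work of Oleinik \cite{Ole}; see also \cite{AWXY,MW}, and \cite{ZW} for monotonic data with degenerate critical points. Without monotonicity, existence is known for analytic data \cite{SC} and for Gevrey data \cite{GM,LY}. The best result is due to Dietert and G\'erard-Varet \cite{DG}. It requires only Gevrey $2$ regularity in $x$, Sobolev regularity and decay in $y$, and compatibility conditions.

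The negative results originate in the paper of G\'erard-Varet and Dormy \cite{GD}. They found that, in the linearization around a shear flow with a non-degenerate critical point, the frequency $k$ grows at a rate of order $|k|^{1/2}$; see also \cite{LiuY}. For the \emph{linearized} equation, non-existence was proved by G\'erard-Varet and Nguyen \cite{GVN} around a stationary profile. De Anna and Kortum \cite{DK} recently proved it around a time-dependent shear flow, for data of Gevrey class $4$. For the \emph{nonlinear} equation, Guo and Nguyen \cite{GN}, improving on \cite{GVN}, showed that there is no Lipschitz flow map from a weighted $H^m$ space to $H^1$. That theorem does not say whether solutions exist, a question left open in \cite{GVN}. To our knowledge it has remained open, in Sobolev as well as in Gevrey spaces.

We write $G^\sigma$ for the class of functions whose derivatives of order $j$ are locally bounded by $C^{j+1}(j!)^\sigma$. For $f=\sum\hat f_ke^{ikx}$ on $\TT$, this means $|\hat f_k|\le Ce^{-c|k|^{1/\sigma}}$. For $\sigma\ge1$, compositions and local inverses of $G^\sigma$ maps are of class $G^\sigma$ \cite{Kom}. Our notion of solution is local and involves no boundary condition.

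\begin{definition}[Regular solutions]\label{def-sol}
Let $\Omega\subset\TT\times\RR_+$ be a rectangle or a strip $\TT\times I$. A {\bf regular solution in $\Omega$} with datum $u_0$ is a pair $(u,v)$ such that, for some $T>0$,
$$u,\ \pa_yu\in W^{1,\infty}((0,T)\times\Omega),\qquad v\in L^\infty((0,T)\times\Omega),$$
the first line of \eqref{prandtl} holds in the sense of distributions, and $u|_{t=0}=u_0$.
\end{definition}

This is the regularity of Oleinik's solutions. Any solution of \eqref{prandtl} in $L^\infty(0,T;H^s(\TT\times(0,R)))$ with $s>4$ is regular in $\TT\times(0,R)$; the time derivatives are bounded by the equation. Our first main result is the following.

\begin{theorem}[No solution beyond Gevrey class $2$]\label{theo-Gevrey}
Let $U$ be constant, and let $U_s(y)$ be a smooth shear layer with $U_s'(y_*)=0\ne U_s''(y_*)$ at some $y_*>0$. Let $\sigma>2$, $m\ge0$ and $0<\e<y_*$, and put $\Omega=\TT\times(y_*-\e,y_*+\e)$. There is a datum $u_0\in U_s+C_c^\infty(\Omega)$ with
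\begin{equation}\label{small}
\sup_{j\ge0}\,(j!)^{-\sigma}\|\pa_x^j(u_0-U_s)\|_{C^m(\Omega)}\le\e
\end{equation}
which admits no regular solution in $\Omega$. Moreover, $u_0$ is of class $G^{\sigma'}$ in $x$ for every $\sigma'>2$.
\end{theorem}

Together with \cite{DG}, this identifies $2$ as the exact Gevrey threshold for the local solvability of the nonlinear equation. Our second main result says that, among smooth non-monotonic data, non-existence is the rule.

\begin{theorem}[Generic non-existence]\label{theo-generic}
Let $P$ be any smooth pressure and $I\subset(0,\infty)$ a compact interval. Let $\mathcal N$ be the open set of $u_0\in C^\infty(\TT\times I)$ such that $\pa_yu_0(x,\cdot)$ takes both signs for some $x$. The data in $\mathcal N$ which admit a regular solution in $\TT\times I$ form a meagre subset of $\mathcal N$.
\end{theorem}

We do not follow the growth of an unstable mode. We show instead that the existence of a solution forces the datum to be regular (Theorems \ref{theo-smooth} and \ref{theo-necessary}). This strategy goes back to Hadamard; see \cite{Met,LMX} for nonlinear first order systems. The main tool is a quadratic form which is indefinite, but decreases along the linearized flow up to lower order terms. It appears when the vorticity is taken as the vertical variable. This change of variables is a relative of Crocco's, and the level sets of the vorticity were used by Brenier \cite{Bre} for inviscid convex profiles. To reach the index $2$ we also need the $G^2$ regularity of monotonic solutions, proved in Section \ref{sec-mono}. Smoothing of monotonic solutions in larger Gevrey classes was obtained in \cite{LWX}.

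Our theorems do not exclude solutions that are merely in $L^\infty_tH^1$, the class used in \cite{GN}, and we do not know whether these exist for our data. In $L^\infty_tH^s$ with $s>4$, however, already the existence requirement in the well-posedness of \cite{GN} fails.

\section{Linear estimates}\label{sec-linear}

We first change variables. Let $(u,v)$ be a regular solution near a point where $\pa_yu_0=0$ and $\pa_y^2u_0\neq0$. The vorticity $\omega=\pa_yu$ satisfies $\omega_t+u\omega_x+v\omega_y=\omega_{yy}$, so $\omega_{yy}$ is bounded. Since $\omega$ is Lipschitz, it follows that $\omega_y$ is $\frac12$-H\"older in $(t,x)$ and Lipschitz in $y$. By the symmetry $(x,u)\mapsto(-x,-u)$ we may assume $\omega_y>0$. Then $(t,x,y)\mapsto(t,x,\omega)$ is locally bi-Lipschitz, and we define $V,q,h$ by
$$V(t,x,\omega)=u,\qquad q(t,x,\omega)=\omega_y,\qquad h=1/q .$$
These functions are defined for $(t,x,p)\in[0,T]\times X\times[-2\rho,2\rho]$, where $T$ is small, $2\rho\le1$, and $X$ is an open arc or $\TT$. They satisfy
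\begin{equation}\label{reg}
\begin{gathered}
V\text{ is Lipschitz},\qquad h\text{ is bounded above and away from }0,\\
h\text{ is $\tfrac12$-H\"older in }(t,x)\text{ and Lipschitz in }p,
\end{gathered}
\end{equation}
and
\begin{equation}\label{hodo}
V_p=ph,\qquad V_t+VV_x+P_x=q-pq_p,\qquad h_t+(Vh)_x+q_{pp}=0 .
\end{equation}
The first two equations follow from the chain rule and $\omega_{yy}=qq_p$. For the third, apply the divergence-free field $\pa_t+u\pa_x+v\pa_y$ to $\varphi(t,x,\omega)$, with $\varphi$ a test function, and integrate. Since $dy=h\,dp$, this gives $\int(h\varphi_t+Vh\varphi_x+q_p\varphi_p)=0$.

Put $\cD=p^{-1}\pa_p$, so that $h=\cD V$. For $K\ge1$, let $\Pi$ be the projection on the frequencies $K/2\le|k|\le2K$ in $x\in\TT$. The frequency localizations of \eqref{hodo} will have the form
\begin{equation}\label{lin}
\begin{aligned}
W_t+\Pi(VW_x)&=G-pG_p+F,\\
g_t+\Pi(Vg_x+hW_x)&=-G_{pp}+\cD F,\qquad g=\cD W,
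\end{aligned}
\end{equation}
where $W,G,F$ are real and in the range of $\Pi$, and $G$ is close to $-q^2g$. In this section $V$ and $h=\cD V$ are defined for all $x\in\TT$ and satisfy \eqref{reg}. We assume that $W$ is Lipschitz, that $g,G$ are Lipschitz in $p$, and that $F,\cD F$ are bounded. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the $L^2$ norm and product in $(x,p)$, or in $x$ for functions that do not depend on $p$.

On an interval $J$ containing $0$ we introduce the symmetric form
$$B(W,Z)=\int_\TT\int_J\cD(WZ)\,dp\,dx=\la\cD W,Z\ra+\la W,\cD Z\ra .$$
Since $\cD(G-pG_p)=-G_{pp}$ and $Z_p=p\cD Z$, an integration by parts gives the cancellation
$$B(G-pG_p,Z)=\la G,\cD Z\ra-\big[\la G_p,Z\ra\big]_{\pa J}.$$
Let $\xi(t,p)$ be smooth, and independent of $p$ near $p=0$. Integrating by parts in $x$ in the transport term, we obtain from \eqref{lin}
\begin{equation}\label{energy}
\begin{aligned}
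\frac12\frac d{dt}B(W,\xi W)={}&\la G,\cD(\xi W)\ra-\big[\la G_p,\xi W\ra\big]_{\pa J}\\
&+\tfrac12B(V_xW,\xi W)+B(F,\xi W)+\tfrac12B(W,\xi_tW).
\end{aligned}
\end{equation}
We use \eqref{energy} either for smooth functions or for $\xi$ compactly supported in $p$. In the second case it is justified because $g\in L^2_tH^1_p$ and $g_t\in L^2_tH_p^{-1}$, and $h_x=\cD V_x$ is only paired with trigonometric polynomials.

The leading term in \eqref{energy} is $-\int\xi q^2g^2$, but $B$ has no sign. For example, take $V=p^2/2$, $G=-g$, $F=0$. Then the real part of $\exp(ikx+bt-bp^2/2)$, with $b=(ik/2)^{1/2}$, solves \eqref{lin}. This is the instability of \cite{GD,DK} in our variables, and $B$ is negative on it.

The next lemma recovers $W$ from $g$. It is an averaging estimate in the spirit of \cite{Bou}. Fix $0\le\theta\in C_c^\infty(-1,1)$ with $\int\theta=1$.

\begin{lemma}\label{lem-av}
Let $0<\delta\le\varkappa\le1$ with $K\varkappa\delta^3=1$, and let $J_0=[p_0-\delta,p_0+\delta]\subset[-\varkappa,\varkappa]$. Let $\alpha$ and $\beta$ be the averages in $p$ of $W$ and $g$ against $\delta^{-1}\theta((p-p_0)/\delta)$. Put $V_*=V|_{p=p_0}$ and
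$$Q=\|g\|+\|G\|+\delta\varkappa^{-1}\|F\|+\delta^2\|\cD F\|,$$
with norms taken on $\TT\times J_0$. If \eqref{lin} holds, then
\begin{gather}
\|\alpha_t+\Pi(V_*\alpha_x)\|\le C(\delta^{-2}\|\alpha\|+\varkappa\delta^{-3/2}Q),\label{av1}\\
\delta^5\frac d{dt}\la\beta,\alpha_x\ra+c\,\varkappa^{-2}\delta^{-1}\|\alpha\|^2\le CQ^2,\label{av2}
\end{gather}
where $c,C>0$ depend only on the upper and lower bounds of $h$.
\end{lemma}

\begin{proof}
For $p\in J_0$ we have $|V-V_*|\le C\varkappa\delta$ and
\begin{equation}\label{osc}
\|W(\cdot,p)-\alpha\|\le C\varkappa\delta^{1/2}\|g\| .
\end{equation}
Also $\|\beta\|\le C\delta^{-1/2}\|g\|$. Average \eqref{lin}, moving the $p$-derivatives of $G$ onto $\theta$. With $\bar h\ge c$ the average of $h$, we get
$$\alpha_t+\Pi(V_*\alpha_x)=R_1,\qquad \beta_t+\Pi(V_*\beta_x+\bar h\alpha_x)=R_2 .$$
Since $\pa_x$ has norm at most $2K=2\varkappa^{-1}\delta^{-3}$ on the range of $\Pi$,
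\begin{align*}
\|R_1\|&\le CK\varkappa\delta\big(\|\alpha\|+\varkappa\delta^{1/2}\|g\|\big)+C\varkappa\delta^{-3/2}\|G\|+C\delta^{-1/2}\|F\|,\\
\|R_2\|&\le CK\varkappa\delta^{1/2}\|g\|+C\delta^{-5/2}\|G\|+C\delta^{-1/2}\|\cD F\|\le C\delta^{-5/2}Q .
\end{align*}
The first bound is \eqref{av1}. In the derivative of $\la\beta,\alpha_x\ra$ the terms with $V_*$ cancel:
$$\frac d{dt}\la\beta,\alpha_x\ra+\la\bar h\alpha_x,\alpha_x\ra=\la R_2,\alpha_x\ra-\la\beta_x,R_1\ra .$$
After multiplication by $\delta^5$, the right side is at most $C\varkappa^{-1}\delta^{-1/2}\|\alpha\|Q+CQ^2$. Since $\|\alpha_x\|\ge K\|\alpha\|/2$ and $\delta^5K^2=\varkappa^{-2}\delta^{-1}$, this gives \eqref{av2}.
\end{proof}

For the Gevrey estimates we need a norm adapted to the critical layer. Take $J=[-\rho,\rho]$ and set
$$\|W\|_\delta^2=\big\|(p^2+\delta^2)^{-1/2}W\big\|^2+\delta^2\|\cD W\|^2+\sum_\pm\|W(\cdot,\pm\rho)\|^2 .$$
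We use the same notation for functions of $p$ alone. For $0<\delta\le1$,
\begin{equation}\label{mult}
\|ZW\|_\delta\le C(\|Z\|_\infty+\|\cD Z\|_\infty)\|W\|_\delta .
\end{equation}
Let now $\delta\le\rho$, and let $\alpha$ be the average of Lemma \ref{lem-av} with $p_0=0$. Integrating by parts on $|p|>\delta$, we find that $B(W,Z)$ is the integral over $\TT$ of
$$\int_{|p|<\delta}\cD(WZ)\,dp+\int_{\delta<|p|<\rho}\frac{WZ}{p^2}\,dp+\sum_\pm\Big(\frac{(WZ)(\pm\rho)}\rho-\frac{(WZ)(\pm\delta)}\delta\Big).$$
We have $\|\alpha\|\le C\delta^{1/2}\|W\|_\delta$, and $\|W(\cdot,p)-\alpha\|\le C\delta^{3/2}\|\cD W\|$ for $|p|\le\delta$. Hence
\begin{equation}\label{B}
\begin{gathered}
|B(W,Z)|\le C\|W\|_\delta\|Z\|_\delta,\\
B(W,W)\ge c\|W\|_\delta^2-C\big(\delta^{-1}\|\alpha\|^2+\delta^2\|\cD W\|^2\big).
\end{gathered}
\end{equation}

\begin{proposition}\label{prop-lin}
Let $h_s=1/q_s$ be a smooth positive function on $J$. There are $\nu,C>0$, depending only on $h_s$ and $\rho$, with the following property. Assume $|h-h_s|+|V_x|+|h_x|\le\nu$ and $\delta=K^{-1/4}\le\rho$. Let $\Gamma$ be a Fourier multiplier with an even symbol $1\le\gamma_k\le\nu K^{1/2}$ on the range of $\Pi$. Then every smooth solution of \eqref{lin} on $[0,T]\times\TT\times J$, with $F-\Gamma W$ in place of $F$, satisfies
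$$\delta^{-1}\|\alpha(0)\|^2+\int_0^T\big(\|g\|^2+\|\Gamma^{1/2}W\|_\delta^2\big)dt\le C\mathcal R,$$
where
\begin{align*}
\mathcal R={}&\|W(T)\|_\delta^2+\sup_{p\in J}\big(\|W(0,\cdot,p)\|^2+\|g(0,\cdot,p)\|^2\big)\\
&+\int_0^T\Big(\|G+q_s^2g\|^2+\|\Gamma^{-1/2}F\|_\delta^2+\sum_\pm\|G_p(t,\cdot,\pm\rho)\|^2\Big)dt .
\end{align*}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem-av} with $p_0=0$ and $\varkappa=\delta$. By \eqref{osc} and $\gamma_k\le\nu\delta^{-2}$,
$$Q\le C\big(\|g\|+\|G+q_s^2g\|+\|\Gamma^{-1/2}F\|_\delta+\nu\delta^{-3/2}\|\alpha\|\big).$$
The quantity $\delta^5|\la\beta,\alpha_x\ra|\le2\delta\|\beta\|\|\alpha\|$ is at most $C\mathcal R$ at $t=0$ and at $t=T$. For small $\nu$, integration of \eqref{av2} therefore bounds $\delta^{-3}\int\|\alpha\|^2$ and $\int Q^2$ by $C\int\|g\|^2+C\mathcal R$. Next, \eqref{av1} gives
$$\delta^{-1}\Big|\frac d{dt}\|\alpha\|^2\Big|\le C(\delta^{-3}\|\alpha\|^2+Q^2),$$
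while $\delta^{-1}\|\alpha(T)\|^2\le C\mathcal R$. Thus
\begin{equation}\label{trace}
\delta^{-1}\|\alpha(0)\|^2+\delta^{-3}\int_0^T\|\alpha\|^2dt\le C\int_0^T\|g\|^2dt+C\mathcal R .
\end{equation}
Now use \eqref{energy} with $\xi=1$. By \eqref{mult} and \eqref{B},
\begin{gather*}
B(\Gamma W,W)\ge c\|\Gamma^{1/2}W\|_\delta^2-C\nu(\delta^{-3}\|\alpha\|^2+\|g\|^2),\\
|B(V_xW,W)|\le C\nu\|W\|_\delta^2,\qquad |B(F,W)|\le C\|\Gamma^{-1/2}F\|_\delta\|\Gamma^{1/2}W\|_\delta .
\end{gather*}
Moreover $\la G,g\ra\le-c\|g\|^2+C\|G+q_s^2g\|^2$, and the boundary term is at most $C\sum_\pm\|G_p(\pm\rho)\|\,\|W\|_\delta$. Finally, $|B(W,W)|\le C\mathcal R$ at $t=0$ and at $t=T$. For small $\nu$ we obtain
$$\int_0^T\big(\|g\|^2+\|\Gamma^{1/2}W\|_\delta^2\big)dt\le C\mathcal R+C\nu\,\delta^{-3}\int_0^T\|\alpha\|^2dt .$$
Together with \eqref{trace}, this proves the proposition.
\end{proof}

\section{No solutions for generic data}\label{sec-generic}

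In this section we prove that a regular solution is smooth in the new variables as soon as its initial vorticity is smooth. Theorem \ref{theo-generic} will follow. Fix a smooth even function $\psi\ge0$, supported in $\frac12\le|k|\le2$, with $\sum_K\psi(k/K)^2=1$ for $|k|\ge1$. Here and below $K=1,2,4,\dots$, and $\Delta$ is the multiplier $\psi(k/K)$.

\begin{proposition}\label{prop-smooth}
Let $V,h$ satisfy \eqref{reg} and \eqref{hodo} on $[0,T]\times X\times[-2\rho,2\rho]$. If $h|_{t=0}$ is smooth, then $V$ and $h$ are smooth on $[0,T)\times X\times(-2\rho,2\rho)$.
\end{proposition}

\begin{proof}
Write $a\in\cH^s$ if $\chi a\in L^2((0,T')\times J';H^s(\TT))$ for all $\chi\in C_c^\infty(X)$, all $T'<T$ and all $J'\Subset(-2\rho,2\rho)$. Consider the statement
\begin{equation}\label{Is}
h\in\cH^s,\qquad V\in\cH^{s+1/3}.
\end{equation}
By \eqref{reg} it holds for $s=\frac13$. We assume it for some $s\ge\frac13$ and prove it for $s+\frac1{12}$.

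\smallskip\noindent\emph{Localization.}
Fix $\chi$, and take $\chi_1\in C_c^\infty(X)$ with $0\le\chi_1\le1$ and $\chi_1=1$ near the support of $\chi$. Replace $V$ and $h$ by $\chi_1V+(1-\chi_1)p^2/2$ and $\chi_1h+1-\chi_1$, and keep $q=1/h$. Then \eqref{reg}, \eqref{Is} and $V_p=ph$ hold on all of $\TT$, and \eqref{hodo} holds near the support of $\chi$. By the composition rule in $H^s\cap L^\infty$, also $q\in\cH^s$. Set
\begin{gather*}
W=\Delta(\chi V),\qquad g=\Delta(\chi h),\qquad G=\Delta(\chi q),\\
r(a,b)=\Delta(\chi ab)-a\Delta(\chi b)-b\Delta(\chi a).
\end{gather*}
For $\mu,\mu'\in\{\frac12,1\}$ and $\kappa\ge\max(\mu,\mu')$, functions on $\TT$ satisfy
\begin{equation}\label{bony}
\Big(\sum_KK^{2\kappa}\|r(a,b)\|^2\Big)^{1/2}\le C\big(\|a\|_{C^{0,\mu}}\|b\|_{H^{\kappa-\mu}}+\|b\|_{C^{0,\mu'}}\|a\|_{H^{\kappa-\mu'}}\big).
\end{equation}
This is a standard consequence of Bony's decomposition $ab=T_ab+T_ba+R(a,b)$ into dyadic blocks $a_{K'},b_{K'}$; see \cite[Chapter 2]{BCD}. Indeed, for $\chi=1$, the $L^2$ norms of $\Delta T_ab-a\Delta b$ and $\Delta R(a,b)$ are at most $C\|a\|_{C^{0,\mu}}\sum_{K'\ge cK}K'^{-\mu}\|b_{K'}\|$, and the term with $T_ba$ is symmetric. For general $\chi$ one uses in addition that $[\Delta,\chi]$ gains one derivative.

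Multiplying \eqref{hodo} by $\chi$ and applying $\Delta$, we obtain \eqref{lin} with
\begin{align*}
F&=-\Pi(V_xW)-\tfrac12\Pi\pa_xr(V,V)+\Delta(\tfrac12\chi'V^2-\chi P_x),\\
\cD F&=-\Pi(V_xg+h_xW)-\Pi\pa_xr(V,h)+\Delta(\chi'Vh).
\end{align*}
Since $hq=1$, we also have $G+q^2g=q(\Delta\chi-r(h,q))$. In $\Pi(h_xW)$ and in $\int h_xW^2dx$, only the frequencies $|k|\le4K$ of $h$ contribute. By \eqref{reg}, $h_x$ may thus be replaced there by a function bounded by $CK^{1/2}$.

Write $Z=\cO_\kappa$ if $\sum_KK^{2\kappa}\|Z\|^2_{L^2((0,T')\times\TT\times J')}<\infty$ for all $T',J'$ as above. Then \eqref{Is} and \eqref{bony} give
\begin{equation}\label{orders}
W,\,F=\cO_{s+1/3},\quad g,\,G=\cO_s,\quad \cD F=\cO_{s-1/6},\quad G+q^2g=\cO_{s+1/2}.
\end{equation}

\smallskip\noindent\emph{Gain for $h$.}
Use \eqref{energy} with $\xi=\xi_0(t)\xi_1(p)\ge0$. Here $\xi_0(0)=1$ and $\xi_0=0$ near $T$. The function $\xi_1\in C_c^\infty(-2\rho,2\rho)$ is even, non-increasing in $|p|$, and equal to $1$ near $0$. At $t=0$ the function $g$ is uniformly $\cO(K^{-\infty})$, because $h|_{t=0}$ is smooth. Hence $W(0,x,p)=W(0,x,0)+\cO(K^{-\infty})$ and
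$$B(W,\xi W)|_{t=0}=\|W(0,\cdot,0)\|^2\int\cD\xi_1\,dp+\cO(K^{-\infty})\le\cO(K^{-\infty}),$$
since $\cD\xi_1\le0$. We integrate \eqref{energy} in time. With $L^2$ norms over the support of $\xi$, the result is
\begin{align*}
\iiint\xi q^2g^2\le{}&C\|G+q^2g\|\|g\|+C\|F\|(\|g\|+\|W\|)\\
&+C\|W\|\big(\|g\|+\|G\|+\|\cD F\|+K^{1/2}\|W\|\big)+\cO(K^{-\infty}).
\end{align*}
By \eqref{orders}, the right side is summable against $K^{2s+1/6}$. So $g$ and $G$ are $\cO_{s+1/12}$.

\smallskip\noindent\emph{Gain for $V$.}
Apply Lemma \ref{lem-av} with $\varkappa=1$ and $\delta=K^{-1/3}$. Multiply \eqref{av2} by $\xi_0^2$ and integrate in time. The initial term is $\cO(K^{-\infty})$. The term with $\xi_0'$ is absorbed, because $\delta^5|\la\beta,\alpha_x\ra|\le C\delta^{3/2}Q\|\alpha\|$. Using \eqref{osc}, we get
$$\int\xi_0^2\|W\|^2_{L^2(\TT\times J_0)}dt\le C\delta^2\int_{\operatorname{supp}\xi_0}Q^2dt+\cO(K^{-\infty}).$$
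Cover $J'$ by such intervals $J_0$ with bounded overlap, and sum. Since $g$, $G$, $\delta F$ and $\delta^2\cD F$ are all $\cO_{s+1/12}$, we find $W=\cO_{s+1/12+1/3}$. Hence \eqref{Is} holds for all $s$.

\smallskip\noindent\emph{Regularity in $t$ and $p$.}
The functions $W$ and $g$ are now $\cO(K^{-\infty})$ in $L^2_{loc}$. They are H\"older continuous uniformly in $K$, so they are also $\cO(K^{-\infty})$ locally uniformly, up to $t=0$. Thus all $x$-derivatives of $V$ and $h$ are locally bounded.

Suppose that $V$ and $h$ belong to the parabolic H\"older class $C^\mu_{loc}$ in $(t,p)$, locally uniformly in $x$. This is true for $\mu=\frac12$. By interpolation, their $x$-derivatives belong to $C^{\mu'}_{loc}$ for every non-integer $\mu'<\mu$. We regard
$$h_t-\pa_p(q^2h_p)=-(Vh)_x$$
as a uniformly parabolic equation with parameter $x$ and smooth initial value. The local Schauder estimates \cite{Lie} give $h\in C_{loc}^{\mu'+1}$. The same follows for $V$, since $V_p=ph$, and $V_t=q-VV_x-P_x$ at $p=0$. Iteration completes the proof.
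\end{proof}

\begin{theorem}\label{theo-smooth}
Suppose that $\pa_yu_0$ is smooth near $(x_0,y_0)$, and that $\pa_yu_0=0\neq\pa_y^2u_0$ at this point. If $u_0$ admits a regular solution in a neighborhood of $(x_0,y_0)$, then $u_0$ is smooth near $(x_0,y_0)$.
\end{theorem}

\begin{proof}
The function $h|_{t=0}$ is determined by $\pa_yu_0$ and is smooth. So $u_0=V(0,x,\pa_yu_0)$ is smooth by Proposition \ref{prop-smooth}.
\end{proof}

For instance, let $U_s$ be as in Theorem \ref{theo-Gevrey}, and let $\chi$ be a cutoff equal to $1$ near $y_*$. Then $U_s(y)+f(x)\chi(y)$ admits no regular solution if $f\in H^m(\TT)\setminus C^\infty(\TT)$, however large $m$ is.

\begin{proof}[Proof of Theorem \ref{theo-generic}]
Let $\mathcal S_n$ be the set of data on $\TT\times I$ having a regular solution for $0<t<1/n$ with
$$\|u\|_{W^{1,\infty}}+\|\pa_yu\|_{W^{1,\infty}}+\|v\|_{L^\infty}\le n .$$
This set is closed under uniform convergence. Indeed, along a subsequence $u$ and $\pa_yu$ converge uniformly and $v$ converges weak$^*$, which suffices to pass to the limit in the equation. It remains to show that $\mathcal S_n\cap\mathcal N$ has empty interior in $C^\infty$.

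Suppose that $\bar u$ is an interior point, and that $\pa_y\bar u(x_0,\cdot)$ takes both signs. Subtract $cy$ from $\bar u$, where $c$ is a small regular value of $\pa_y\bar u(x_0,\cdot)$. We may then assume that $\bar u$ has a non-degenerate critical point $(x_0,y_0)$ with $y_0$ interior to $I$. For some $m\ge3$ and $\e>0$, the set $\mathcal S_n$ contains all smooth data within $\e$ of $\bar u$ in $C^m$. Choose $f\in C^m(\TT)$ of norm less than $\e$ which is smooth in no neighborhood of $x_0$. By mollification and closedness, $\bar u+f(x)\in\mathcal S_n$. This datum has the smooth vorticity $\pa_y\bar u$, which contradicts Theorem \ref{theo-smooth}.
\end{proof}

\section{Nonlinear ill-posedness in Gevrey spaces}\label{sec-Gevrey}

We now take $P_x=0$. Let $U_s$ be a polynomial with $U_s''>0$ on a compact interval $I$, and let $[-2\rho,2\rho]$ lie in the interior of $U_s'(I)$, with $2\rho\le1$. Denote by $V_s(p)$, $h_s(p)$, $q_s(p)$ the functions associated with $U_s$ in Section \ref{sec-linear}. Fix $L\in C_c^\infty(-\rho/2,\rho/2)$ with $L(0)\ne0$. For a small $f\in C^\infty(\TT)$, define $u_0$ on $\TT\times I$ by
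\begin{equation}\label{data}
u_0\big(x,\,y-f(x)L'(p)\big)=U_s(y)+f(x)\big(L(p)-pL'(p)\big),\qquad p=U_s'(y).
\end{equation}
To first order in $f$, this is $U_s+fL(U_s')$. Differentiation in $y$ shows that $\pa_yu_0=p$ at the displaced point. Therefore
\begin{equation}\label{data2}
V|_{t=0}=V_s+f\,(L-pL'),\qquad h|_{t=0}=h_s-fL'' .
\end{equation}

\begin{theorem}\label{theo-necessary}
There is $\e_0=\e_0(U_s,\rho,L)>0$ such that, if $\|f\|_{C^2}\le\e_0$ and the datum \eqref{data} admits a regular solution in $\TT\times I$, then $f\in G^2$.
\end{theorem}

\begin{proof}
We may decrease $T\le1$ freely. By Proposition \ref{prop-smooth}, $V$ and $h$ are smooth for $t\le T$ and $|p|\le3\rho/2$.

Near $p=\pm\rho$ we have $V_p\ne0$, and we define $w$ by $w(t,x,V(t,x,p))=|p|$. Since $q-pq_p=q^2V_{pp}$, the function $w(t,x,\eta)$ solves the Crocco equation $w_t+\eta w_x=w^2w_{\eta\eta}$. By \eqref{data2}, it has the same initial value as the solution $\bar w(t,\eta)$ associated with the shear flow $\sum_nt^nU_s^{(2n)}(y)/n!$. This flow is a polynomial, so $\bar w$ is analytic. By Theorem \ref{theo-mono} below and the inverse function theorem, $V$ and $q=p/V_p$ are of class $G^2$ near $p=\pm\rho$ for small $t\ge0$. Hence, for some $c_1>0$,
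\begin{equation}\label{lateral}
\sup_{0\le t\le T}|\pa_p\hat q_k(t,\pm\rho)|\le Ce^{-c_1|k|^{1/2}} .
\end{equation}

From now on $p\in J=[-\rho,\rho]$. We use exponential weights in the manner of \cite{FT}. Let $N\ge1$ and $0\le\lambda\le\lambda_1:=\min(1,c_1/2,\nu/4)$, with $\nu$ from Proposition \ref{prop-lin}. Set
$$\gamma_k=1+\lambda\min(|k|,N)^{1/2},\qquad a_k=|k|e^{(T-t)\gamma_k},\qquad e_k=e^{\frac5{12}(T-t)(\gamma_k-1)} .$$
Since $\sqrt2-1<\frac5{12}$, we have
\begin{equation}\label{subadd}
e^{(T-t)\gamma_k}\le e^{(T-t)\gamma_l}\,e_j\qquad\text{if }|k|\le|l|+|j|\text{ and }|j|\le|l| .
\end{equation}
Define
\begin{align*}
E^2&=\sum_{k\ne0}\int_0^Ta_k^2\Big(\|\hat h_k\|_{L^2(J)}^2+\gamma_k\|\hat V_k\|^2_{|k|^{-1/4}}\Big)dt,\\
M(\lambda)&=\sum_k(1+|k|)\sup_{t,p}\ e_k\Big(|\widehat{(V-V_s)}_k|+|\widehat{(h-h_s)}_k|\Big).
\end{align*}
For fixed $N$, both are finite and $M$ is continuous in $\lambda$.

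\smallskip\noindent\emph{Step 1.}
We claim that there are $\e_*\in(0,\nu)$, depending only on $U_s$ and $\rho$, and $C_*$, independent of $N$ and $\lambda$, such that
\begin{equation}\label{claim}
M(\lambda)\le\e_*\quad\Longrightarrow\quad E^2+\sum_ka_k(0)^2|\hat f_k|^2\le C_* .
\end{equation}
Let $A$ be the multiplier $A_k=\psi(k/K)a_k$, and let $\delta=K^{-1/4}$. Then $W=AV$, $g=Ah$ and $G=Aq$ solve \eqref{lin} with source $F-\Gamma W$, where $F=\Pi(VW_x)-A(VV_x)$. For $K/2\le|k|\le2K$,
$$\hat F_k=\sum_{j+l=k}il\,(A_l-A_k)\hat V_j\hat V_l .$$
The terms with $j=0$ or $l=0$ vanish. In any other term, let $n$ be the one of $j,l$ with the larger modulus, and $n'$ the other. Then $|n|\ge|k|/2$, and
\begin{equation}\label{comm}
|l|\,|A_l-A_k|\le C\,\frac{|k|}{|n|}\,|n'|e_{n'}\,(\gamma_k\gamma_n)^{1/2}a_n .
\end{equation}
Indeed, suppose first that $|j|\le|l|/2$. For $k'$ between $l$ and $k$, \eqref{subadd} gives $|\pa_{k'}A_{k'}|\le C|l|^{-1}\gamma_la_le_j$. Since $|k|\sim|l|$ and $\gamma_k\sim\gamma_l$, the mean value theorem yields \eqref{comm}. In the remaining case, $|l|\le2|n'|$. Then $A_k\le(|k|/|n|)a_ne_{n'}$ by \eqref{subadd}. Also $A_l\le4(|k|/|n|)a_n$, because $A_l=0$ unless $|l|\le4|k|$. This proves \eqref{comm}.

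We have $\|\hat V_n\|_\delta\le C(|n|/|k|)^{1/4}\|\hat V_n\|_{|n|^{-1/4}}$, and each $k$ belongs to at most three blocks. So \eqref{mult}, \eqref{comm} and Young's convolution inequality give
\begin{equation}\label{Fest}
\sum_K\int_0^T\|\Gamma^{-1/2}F\|_\delta^2\,dt\le CM^2E^2 .
\end{equation}

Next, expanding $q=1/h$ around $h_s$,
$$G+q_s^2g=A\sum_{n\ge2}(-1)^nq_s^{n+1}(h-h_s)^n .$$
Suppose $k=k_1+\dots+k_n$, with $k_1$ of largest modulus. Repeated use of \eqref{subadd} gives $a_k\le n\,a_{k_1}e_{k_2}\cdots e_{k_n}$. Therefore, for small $\e_*$,
\begin{equation}\label{Gest}
\sum_K\int_0^T\|G+q_s^2g\|^2dt\le\Big(\sum_{n\ge2}n^2\|q_s\|_\infty^{n+1}M^{n-1}E\Big)^2\le CM^2E^2 .
\end{equation}
The constants in \eqref{Fest} and \eqref{Gest} depend only on $U_s$ and $\rho$.

Proposition \ref{prop-lin} applies to all $K\ge K_0$, with $K_0$ independent of $N$ and $\lambda$. By \eqref{data2}, the initial terms in $\mathcal R$ are at most $C_L\|A(0)f\|^2$, whereas
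$$\alpha(0)=\big(L(0)+\cO(\delta^2)\big)A(0)f .$$
For large $K_0$, the term $\delta^{-1}\|\alpha(0)\|^2$ thus absorbs the initial terms and still controls $\|A(0)f\|^2$. The sum over $K$ of $\|W(T)\|_\delta^2$ is bounded, since $a_k(T)=|k|$ and $V,h$ are smooth. The sum of the lateral terms is bounded by \eqref{lateral}. The blocks $K<K_0$ make a bounded contribution to the left side of the bound in \eqref{claim}. All these bounds are uniform in $N$ and $\lambda$. Summing over $K$, we find
$$E^2+\sum_ka_k(0)^2|\hat f_k|^2\le CM^2E^2+C',\qquad C=C(U_s,\rho).$$
This proves \eqref{claim}.

\smallskip\noindent\emph{Step 2.}
The number $M(0)$ does not depend on $N$. By \eqref{data2} and smoothness, $M(0)\le C\|f\|_{C^2}+o(1)$ as $T\to0$. We choose $\e_0$, and then $T$, so that $M(0)\le\e_*/2$. We show that there is $\lambda_0\in(0,\lambda_1]$, independent of $N$, such that for $\lambda\le\lambda_0$
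\begin{equation}\label{boot}
M(\lambda)\le\e_*\quad\Longrightarrow\quad M(\lambda)\le\tfrac34\e_* .
\end{equation}
Let $\phi$ be $\hat V_k$ or $\hat h_k$, with $k\neq0$. By \eqref{claim}, $\iint a_k^2|\phi|^2\,dp\,dt\le C$. By smoothness, $|\phi|\le C|k|^{-18}$ and $|\nabla_{t,p}\phi|\le C_0$. Fix $(t,p)$ and let $b=|\phi(t,p)|$. For large $|k|$, there is a square of side $b/(4C_0)$ in $[0,T]\times J$ with a corner at $(t,p)$. On it, $|\phi|\ge b/2$ and $a_k\ge a_k(t)/2$. Thus $b^2a_k(t)\le C$, and
$$e_k(t)\,b\le\big(b^2a_k(t)\big)^{5/12}\,b^{1/6}\le C|k|^{-3}.$$
So the frequencies $|k|>K_1$ contribute at most $\e_*/8$ to $M(\lambda)$, for some $K_1$ independent of $N$ and $\lambda$. The others contribute at most $e^{\lambda\sqrt{K_1}}M(0)$, which is at most $5\e_*/8$ for small $\lambda$. This proves \eqref{boot}.

By continuity in $\lambda$, we have $M(\lambda_0)\le\e_*$ for every $N$. Letting $N\to\infty$ in \eqref{claim}, we obtain $\sum_k|k|^2e^{2T\lambda_0|k|^{1/2}}|\hat f_k|^2\le C_*$. Hence $f\in G^2$.
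\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-Gevrey}]
By symmetry we may assume $U_s''(y_*)>0$. Using a cutoff at a small scale, replace $U_s$ near $y_*$ by its Taylor polynomial of degree $\max(m,2)$. This changes $U_s$ by at most $\e/2$ in $C^m$. We may therefore work in the setting of this section, with $I\subset(y_*-\e,y_*+\e)$. Choose $L\in G^2$ and
$$f=\kappa f_0,\qquad f_0(x)=\sum_{k\ge2}e^{-\sqrt k/\log k}\cos kx,$$
with $\kappa>0$ small. The function $f_0$ belongs to $G^{\sigma'}$ for all $\sigma'>2$, but not to $G^2$. Define $u_0$ by \eqref{data} on $\TT\times I$, and by $u_0=U_s$ elsewhere; the two agree near the ends of $I$. By Theorem \ref{theo-necessary}, $u_0$ admits no regular solution in $\TT\times I$, hence none in $\Omega$.

By the inverse function theorem, $u_0-U_s=f(x)\Psi(f(x),y)$ on $\TT\times I$, with $\Psi\in G^2$ independent of $f$. Hence, for every $\sigma'>2$,
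$$\|\pa_x^j(u_0-U_s)\|_{C^m}\le\kappa\,C^{j+1}(j!)^{\sigma'},$$
with $C$ independent of $j$ and of small $\kappa$. Taking $\sigma'<\sigma$ and $\kappa$ small gives \eqref{small}.
\end{proof}

\section{Gevrey regularity of monotonic solutions}\label{sec-mono}

It remains to prove the result behind \eqref{lateral}. It concerns the Crocco equation
\begin{equation}\label{crocco}
w_t+\eta w_x=w^2w_{\eta\eta},\qquad x\in\TT,
\end{equation}
with no boundary condition in $\eta$. The proof is independent of the previous sections.

\begin{theorem}\label{theo-mono}
Let $\bar w(t,\eta)>0$ be an analytic solution of \eqref{crocco} near $(0,\eta_0)$. Let $w$ be a smooth solution for $0\le t\le T_0$, $x\in\TT$ and $\eta$ near $\eta_0$, with $w=\bar w$ at $t=0$. Then $w$, extended by $\bar w$ to $t<0$, is of class $G^2$ in a neighborhood of $\{0\}\times\TT\times\{\eta_0\}$.
\end{theorem}

We will take the Fourier transform in $(t,x)$, with dual variable $\zeta=(\tau,k)\in\RR^2$. For $\eta\in[-1,1]$ put
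$$Y=\tau+k\eta,\qquad \varrho=1+|Y|+|k|^{2/3},\qquad D=1-\eta^2 .$$
Primes denote derivatives in $\eta$, and $\|\cdot\|$ is now the norm of $L^2(-1,1)$. We need a weight which is bounded at $\eta=\pm1$, of size $|\zeta|^{1/2}$ inside, subadditive in $\zeta$, and flat in $\eta$ where $Y=0$. We take
$$\varphi(\eta,\zeta)=\lambda(1+|\Lambda|^2)^{1/4},\qquad \Lambda=D^4k+\big(iD^3-(D^4)'\big)Y .$$
Since $\Lambda$ is linear in $\zeta$, and $|\Lambda|$ is comparable to $D^4|k|+D^3|Y|$, we have
\begin{equation}\label{weight}
\begin{gathered}
\varphi(\eta,\zeta_1+\zeta_2)\le\varphi(\eta,\zeta_1)+\varphi(\eta,\zeta_2),\qquad \varphi\le C\lambda(1+D^3|\zeta|)^{1/2},\\
\varphi\ge c\lambda|\zeta|^{1/2}\quad\text{for }|\eta|\le\tfrac12 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-ode}
There are absolute constants $\lambda_2,C>0$ such that, for $0<\lambda\le\lambda_2$, the problem $iYz-z''=F$, $z(\pm1)=b_\pm$, has a unique solution, and
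$$\|e^\varphi z\|_{L^\infty}+\|e^\varphi z''\|\le C\|e^\varphi F\|+C(1+|\zeta|)^{3/4}(|b_+|+|b_-|).$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-ode}]
Assume first $b_\pm=0$. We begin with the unweighted estimate
\begin{equation}\label{airy}
\|\varrho z\|+\|\varrho^{1/2}z'\|+\|z''\|\le C\|F\| .
\end{equation}
Testing against $z$ gives $\|z'\|^2\le\|F\|\|z\|$. This yields unique solvability and $\|z\|+\|z'\|\le C\|F\|$. For $k\ne0$, let $\kappa=|k|^{2/3}$. Test against $Y(Y^2+\kappa^2)^{-1/2}z$ and take imaginary parts:
$$\frac\kappa{\sqrt2}\int_{|Y|\ge\kappa}|z|^2\le\|F\|\|z\|+\kappa^{1/2}\|z\|\|z'\| .$$
The set $\{|Y|<\kappa\}$ has length at most $2\kappa^{-1/2}$, and $\|z\|_{L^\infty}^2\le2\|z\|\|z'\|$. Thus $\kappa\|z\|^2\le C\|F\|\|z\|+C\kappa^{1/2}\|z\|^{3/2}\|F\|^{1/2}$, whence
$$\kappa\|z\|+\kappa^{1/2}\|z'\|\le C\|F\|,\qquad |k|\|z\|\|z'\|\le C\|F\|^2 .$$
Two integrations by parts give
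$$\|Yz\|^2+\|z''\|^2\le\|F\|^2+2|k|\|z\|\|z'\|,\qquad \|\varrho^{1/2}z'\|^2\le\|z''\|\|\varrho z\|+|k|\|z\|\|z'\|,$$
and \eqref{airy} follows.

We turn to the weight. We have $\Lambda'=iD^3k+\cO(D^2|Y|)$; the real part of the term in $k$ cancels. Also $\operatorname{Im}\Lambda=D^3Y$ and $|\Lambda''|\le C(D^2|k|+D|Y|)$. So $S=|\Lambda|^2$ satisfies
$$|S'|\le C|\Lambda|D^2|Y|,\qquad |S''|\le C|\Lambda|(D^2|k|+D|Y|).$$
Since $|\Lambda|\ge c(D^4|k|+D^3|Y|)$, this gives
$$|\varphi'|\le C\lambda|Y|^{1/2},\qquad |\varphi''|\le C\lambda(|k|^{1/2}+|Y|)\le C\lambda\varrho .$$
The function $Z=e^\varphi z$ solves
$$iYZ-Z''=e^\varphi F+R,\qquad R=e^\varphi z''-Z''=-2\varphi'Z'+(\varphi'^2-\varphi'')Z .$$
Here $\|R\|\le C\lambda(\|\varrho^{1/2}Z'\|+\|\varrho Z\|)$. For small $\lambda$, \eqref{airy} applied to $Z$ proves the lemma when $b_\pm=0$.

In general, subtract $z_b=\sum_\pm b_\pm\chi((1+|\zeta|)^{1/2}(1\mp\eta))$, where $\chi\in C_c^\infty(-1,1)$ and $\chi(0)=1$. On the support of $z_b$ the weight $\varphi$ is bounded, by \eqref{weight}. Moreover $\|z_b\|_{L^\infty}+\|Yz_b\|+\|z_b''\|\le C(1+|\zeta|)^{3/4}(|b_+|+|b_-|)$.
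\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-mono}]
Let $w_0=\bar w(0,\eta_0)$. Equation \eqref{crocco} is invariant under
$$t=\ell^2\tilde t/w_0^2,\qquad x=\eta_0t+\ell^3\tilde x/w_0^2,\qquad \eta=\eta_0+\ell\tilde\eta,\qquad w=w_0\tilde w .$$
This changes the period in $x$, which is harmless since Lemma \ref{lem-ode} holds for all real $k$. We drop the tildes. As $\ell\to0$, $\bar w$ tends to $1$ uniformly on bounded complex sets.

Fix a cutoff $\chi\in G^2$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Put $w^\sharp=1+\chi(t)(\bar w-1)$. Define the norms
$$|z|_\infty=\sum_k\int\|e^\varphi\hat z\|_{L^\infty_\eta}\,d\tau,\qquad |z|_2=\sum_k\int\|e^\varphi\hat z\|_{L^2_\eta}\,d\tau,$$
with the Fourier transform normalized so that products become convolutions. By \eqref{weight}, $|az|_r\le|a|_\infty|z|_r$ for $r=2,\infty$. Let $\e_1$ be a small absolute constant. Choosing $\lambda\le\lambda_2$ small, and then $\ell$ small, we have
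$$|w^\sharp-1|_\infty+|w^\sharp_\eta|_\infty+|w^\sharp_{\eta\eta}|_\infty\le\e_1 .$$

The Taylor series at $t=0$ of a smooth solution of \eqref{crocco} is determined by its initial value. Hence $z=w-\bar w$, extended by zero to $t<0$, is smooth. It follows that $b_\pm=\chi(t/T)z|_{\eta=\pm1}$ tends to zero in $C_c^\infty$ as $T\to0$. We fix $T\le1$ so small that
$$\sum_\pm\sum_k\int(1+|\zeta|)^{3/4}|\hat b_\pm|\,d\tau\le\e_1,\qquad |z|+|z_\eta|\le\e_1\quad\text{for }t\le T .$$
For $t\le T/2$, the function $z$ solves
\begin{equation}\label{zeq}
z_t+\eta z_x-z_{\eta\eta}=\big((w^\sharp+z)^2-1\big)z_{\eta\eta}+(2w^\sharp+z)w^\sharp_{\eta\eta}z,\qquad z|_{\eta=\pm1}=b_\pm .
\end{equation}

\smallskip\noindent\emph{Regularity in $(t,x)$.}
Consider \eqref{zeq} for all $t\in\RR$. On a ball of radius $C\e_1$ for the norm $|z|_\infty+|z_{\eta\eta}|_2$, the right side is Lipschitz with values in $|\cdot|_2$, with constant $\cO(\e_1)$, and it vanishes at $z=0$. By Lemma \ref{lem-ode} and the contraction principle, \eqref{zeq} has a real solution $z^*$ in this ball.

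Let $w^*=w^\sharp+z^*$ and $d=z-z^*$, and write $w=w^\sharp+z$ for $t\le T/2$. For these times $d$ vanishes at $\eta=\pm1$ and solves
$$d_t+\eta d_x-w^2d_{\eta\eta}=(w+w^*)w^*_{\eta\eta}\,d .$$
The functions $d$, $d_\eta$, $d_{\eta\eta}$ and $d_t+\eta d_x$ are bounded in $(t,x)$ with values in $L^2_\eta$. After mollification in $(t,x)$, we may thus test against $d$. The quantities $|w-1|$, $|w_\eta|$ and $\|w^*_{\eta\eta}\|$ are uniformly $\cO(\e_1)$. So the Sobolev and Poincar\'e inequalities in $\eta$ give
$$\frac d{dt}\iint d^2\,dx\,d\eta\le-c\iint d^2\,dx\,d\eta .$$
Since $d$ stays bounded as $t\to-\infty$, it vanishes. Thus $z=z^*$ for $t\le T/2$.

\smallskip\noindent\emph{Regularity in $\eta$.}
Let $\mathcal A_\mu$ be the algebra of functions of $(t,x)$ with norm $\|a\|_{\mathcal A_\mu}=\sum_k\int e^{\mu|\zeta|^{1/2}}|\hat a|\,d\tau$, with the constants adjoined. For a small $\mu\le1$, \eqref{weight} shows that $z^*$ is a $C^1$ function of $\eta\in[-\frac12,\frac12]$ with values in $\mathcal A_\mu$, and that $\|w^*-1\|_{\mathcal A_\mu}\le\frac12$. Moreover, $w^\sharp$ is analytic in $\eta$ with values in $\mathcal A_\mu$. We write \eqref{zeq} as
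\begin{equation}\label{sideways}
z^*_{\eta\eta}=(w^\sharp+z^*)^{-2}\big(z^*_t+\eta z^*_x-(2w^\sharp+z^*)w^\sharp_{\eta\eta}z^*\big).
\end{equation}
This shows that $z^*$ is smooth in $\eta$ with values in $\mathcal A_{\mu'}$ for all $\mu'<\mu$.

We bound its Taylor coefficients $c_n$ at a point $\eta_1\in(-\frac12,\frac12)$ by the classical method of Nagumo. Put $[a]_n=\sup_{0<r\le\mu}r^n\|a\|_{\mathcal A_{\mu-r}}$. These norms decrease with $n$, and
$$[ab]_{n+n'}\le[a]_n[b]_{n'},\qquad [\pa_ta]_{n+2}+[\pa_xa]_{n+2}\le C(n+1)^2[a]_n .$$
The second inequality follows from $|\zeta|e^{-r'|\zeta|^{1/2}}\le Cr'^{-2}$ with $r'=r/(n+1)$. Let $x_n=[c_n]_n$ and $\mathcal X(s)=\sum x_ns^n$. Expand the right side of \eqref{sideways} in powers of $\eta-\eta_1$ and $z^*-c_0$. Each term contains at most one differentiated factor. It costs $C(n+1)^2$ at order $n$, which is compensated by the factor $(n+2)(n+1)$ on the left side. Hence $x_{n+2}$ is at most the coefficient of $s^n$ in $\Phi(s,\mathcal X-x_0)$, where $\Phi$ is a convergent power series with non-negative coefficients. So $\mathcal X$ is majorized by the analytic solution of
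$$\mathcal X=x_0+x_1s+s^2\Phi(s,\mathcal X-x_0).$$
The series $\Phi$ and the bounds on $x_0,x_1$ can be chosen independently of $\eta_1$. Therefore $\|\pa_\eta^nz^*\|_{\mathcal A_{\mu/2}}\le C^{n+1}n!$ for $|\eta|<\frac12$. It follows that $w=\bar w+z^*$ is of class $G^2$ for $|t|<T/2$ and $|\eta|<\frac12$.
\end{proof}

\end{document}
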